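\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Win}{\mathrm{Win}}

\begin{document}
\title{On Optimal Simple Auctions with Correlated Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the following design problem. A seller has $m$ items, and $n$ bidders have subadditive valuations drawn from an arbitrary joint distribution. Each bidder submits one sealed bid of $\mathrm{poly}(m)$ bits. How small can the price of anarchy be? For independent valuations, simultaneous first-price auctions achieve $2$. For correlated valuations, the answer was known only to lie between $m^{1/4-\varepsilon}$ and $O(\sqrt m)$. We determine it up to a constant factor:
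\begin{itemize}
\item There is an auction, making no use of the distribution, whose price of anarchy is at most $12\min\{\lceil n^{1/3}\rceil,\lceil m^{1/4}\rceil\}$. It flips a coin between simultaneous first-price auctions and a pay-your-bid matching auction.
\item There is a distribution of binary XOS valuations on which every equilibrium of every auction with polynomial-length bids loses a factor $\Omega(\min\{n^{1/3},m^{1/4}\})$.
\end{itemize}
We also treat longer bids. With $B$ bits per bidder, $m^4\le B\le 2^m$, the optimal price of anarchy is $\min\{n^{1/3},(m/\log B)^{1/4}\}$ up to a factor $O(\log m)$.
\end{abstract}

\section{Introduction}

A sealed-bid auction with short bids can lose welfare for two reasons. A bidder cannot describe her whole valuation, and she does not know which part of it will matter. She may also prefer not to say what the auctioneer would like to hear. When valuations are independent and subadditive, the two effects together cost only a factor of two. When valuations are correlated, the first effect alone costs a polynomial factor. It is natural to expect the second to add to this loss, since a bidder who is unsure what will be available risks paying for items she cannot use.

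Theorems~\ref{thm:upper} and~\ref{thm:lower} show that, in the worst case, \emph{incentives add only a constant factor to the loss}. Every equilibrium of one elementary auction has a welfare guarantee of the same order as the best that fully cooperative bidders could obtain with messages of polynomial length.

\subsection{Simple Auctions: what was known?}

In a combinatorial auction, bidder $i$ has a monotone valuation $v_i:2^{[m]}\to\R_{\ge0}$ with $v_i(\emptyset)=0$. The welfare of disjoint bundles $S_1,\dots,S_n$ is $\sum_i v_i(S_i)$. A valuation has exponential size, so one looks for auctions with short bids and judges them by their \emph{price of anarchy}: the worst ratio of expected optimal welfare to expected equilibrium welfare. The standard example sells each item in its own auction~\cite{CKS08}. For independent subadditive valuations,\footnote{A valuation is subadditive if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is binary XOS if $v(T)=\max_{K\in\mathcal K}|T\cap K|$ for some family $\mathcal K$ of sets, called clauses. Binary XOS valuations are subadditive.} Feldman, Fu, Gravin and Lucier~\cite{FFGL13} proved that simultaneous first-price auctions have price of anarchy at most $2$. Roughgarden~\cite{R14} then asked which simple auctions are \emph{optimal}. He showed that no auction with subexponential-length bids improves on the factor $2$ at approximate equilibria.

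Independence is essential to the upper bound. Under correlation, the price of anarchy of item bidding is $\Omega(n^{1/4})$ with second-price payments~\cite{BR11} and $\Omega(n^{1/6})$ with first-price payments~\cite{FFGL13}. Dobzinski, Nisan and Oren~\cite{DNO14} showed that the obstacle is not specific to item bidding: no simultaneous protocol with short messages achieves an $m^{1/4-\varepsilon}$-approximation, even with cooperative bidders.

The upper bounds are far from this. The best guarantees we know of for strategic bidders with correlated valuations are $O(\sqrt m)$, from the truthful mechanism of Dobzinski, Nisan and Schapira~\cite{DNS05} and the greedy auctions of Lucier and Borodin~\cite{LB10}. The $\tilde O(m^{1/3})$-approximate protocol of~\cite{DNO14} assumes that bidders follow instructions. Thus the correlated version of Roughgarden's question was open, even at the level of the exponent.

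\subsection{Optimal Auctions under Correlation}

We make the class of competitors as broad as possible.

\begin{definition}[$B$-bit auction]
Each bidder chooses one of at most $2^B$ bids, simultaneously with the others. The allocation and payments are an arbitrary randomized function of the bids.
\end{definition}

Our auction is the following.

\begin{algorithm}[ht]
\floatname{algorithm}{Auction}
\caption{Item bids or a matching}\label{auc:main}
\begin{algorithmic}[1]
\STATE Each bidder $i$ submits two vectors $b_i,\beta_i\in\R_{\ge0}^m$. The auctioneer then flips a fair coin.
\STATE \textbf{Heads:} each item $j$ goes to a bidder maximizing $b_{ij}$, who pays $b_{ij}$.
\STATE \textbf{Tails:} the auctioneer finds a maximum-weight matching of bidders to items under the weights $\beta_{ij}$. A bidder $i$ matched to $j$ receives $j$ and pays $\beta_{ij}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
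For subadditive valuations with an arbitrary joint distribution, and any tie-breaking rule, Auction~\ref{auc:main} has price of anarchy at most $12\min\{\lceil n^{1/3}\rceil,\lceil m^{1/4}\rceil\}$. If all values are integers in $[0,V]$, then bids can be restricted to $O(m\log(mV))$ bits at the cost of a further factor $2$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $c\ge1$ there is $\gamma>0$ such that, for all $n$ and $m$, some distribution of binary XOS valuations has the following property. In every Bayes--Nash equilibrium of every $m^c$-bit auction, the expected optimal welfare is at least $\gamma\min\{n^{1/3},m^{1/4}\}$ times the expected welfare.
\end{theorem}

The distribution in Theorem~\ref{thm:lower} is fixed before the auction, so the auction may be tailored to it. The proof makes no use of incentives. Binary XOS valuations take integer values in $[0,m]$, so the discretized version of Auction~\ref{auc:main} is among the auctions covered.

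\subsection{Extensions and Implications}

The guarantee of Theorem~\ref{thm:upper} holds for a much larger class of outcomes than Bayes--Nash equilibria (Definition~\ref{def:eq}). In particular, it survives when bidders receive arbitrary extra signals about one another.

The matching auction extends to bids on bundles of bounded size. This gives the tradeoff between bid length and efficiency.

\begin{theorem}\label{thm:tradeoff}
Consider subadditive valuations with integer values in $[0,m]$, and let $m^4\le B\le2^m$. Up to a factor $O(\log m)$, the smallest price of anarchy of a $B$-bit auction under correlation is
\[
\min\bigl\{n^{1/3},\,(m/\log B)^{1/4}\bigr\}.
\]
\end{theorem}

\subsection{Preliminaries and Roadmap}

Distributions of valuation profiles have finite support. Utility is value minus payment. For $p\in\R^m$ we write $p(S)=\sum_{j\in S}p_j$, and $\one_S$ is the indicator vector of $S$. We write $\OPT$ for the expected optimal welfare and $H_\ell=\sum_{k\le\ell}1/k$.

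\begin{definition}\label{def:eq}
A joint distribution of valuations and bids is a \emph{coarse equilibrium} if, for every bidder $i$, every valuation $v_i$ in the support and every fixed bid, her expected utility given $v_i$ does not increase when her bid is replaced by that fixed bid.
\end{definition}

Every Bayes--Nash equilibrium, with or without extra signals, is a coarse equilibrium. Our upper bounds hold for all coarse equilibria. Our lower bounds hold for all profiles of mixed strategies in which each bid depends only on the bidder's own valuation. A $B$-bit auction with a finitely supported distribution is a finite game, so it has a Bayes--Nash equilibrium.

Section~\ref{sec:toy} explains the exponents on a small example. Section~\ref{sec:warmup} develops two basic tools and proves a bound of $O(\sqrt m)$. Section~\ref{sec:samples} contains the main bidding lemma and our positive results, and Section~\ref{sec:lb} contains the lower bounds. Appendix~\ref{app:related} gives further background, and Appendix~\ref{app:proofs} supplies the deferred proofs.

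\section{Intuition for the Exponent: One Cheap Item}\label{sec:toy}

This section is informal and is not used later. A bidder wants any one of $d$ items, at value $1$. One of them, uniformly random from her point of view, costs $1/(2r)$. The others cost $1$. Suppose that she never risks paying more than half her value. Under item bidding she can then try $r$ items, and she finds the cheap one with probability $r/d$.

If $d\le r^2$, she keeps an $\Omega(1/r)$ share of her value as utility. If $d>r^2$, then other bidders are paying about $r^2$ for the expensive items. This revenue covers a $1/r$ share of the value of $r^3$ bidders like her. So item bidding should lose only a factor $O(r)$ when at most $r^3$ bidders need to be served.

The matching auction has no difficulty with this example, since she can bid on all $d$ items and will be charged for at most one. It struggles only when bidders need large bundles, and it loses a factor $r$ on bundles of size $r$. For both auctions to lose more than $r$, the market must contain more than $r^3$ winners who each need more than $r$ items. That takes $r^4$ items.

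\section{Warmup: An $O(\sqrt m)$ Bound}\label{sec:warmup}

We analyze a family of auctions indexed by $\ell\in[m]$. For $\ell=1$ it is Auction~\ref{auc:main}.\footnote{When $\ell=1$, a bidder's declared value is that of her best item. We then take the maximizing allocation to give each bidder at most one item.}

\begin{algorithm}[ht]
\floatname{algorithm}{Auction}
\caption{Item bids or bundles of size $\ell$}\label{auc:general}
\begin{algorithmic}[1]
\STATE Each bidder $i$ submits $b_i\in\R_{\ge0}^m$ and, for every bundle $S$ with $1\le|S|\le\ell$, a vector $\beta_i^S\in\R_{\ge0}^m$ supported on $S$. Her \emph{declared value} is $\beta_i(T)=\max_S\beta_i^S(T)$. The auctioneer flips a fair coin.
\STATE \textbf{Heads:} each item $j$ goes to a bidder maximizing $b_{ij}$, who pays $b_{ij}$.
\STATE \textbf{Tails:} the auctioneer chooses disjoint bundles $T_i$ maximizing $\sum_i\beta_i(T_i)$. Bidder $i$ receives $T_i$ and pays $\beta_i(T_i)$.
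\end{algorithmic}
\end{algorithm}

We begin with heads, from the viewpoint of one bidder with subadditive valuation $v$. Let $p$ be the random vector of highest competing bids. Call $b\in\R_{\ge0}^m$ \emph{safe} if $b(T)\le v(T)/2$ for all $T$, and put
\[
\Win(b,p)=\{j:b_j\ge p_j\},\qquad g=\sup_{b\text{ safe}}\E\,v(\Win(b,p)).
\]
If she bids a safe $b$ plus $\varepsilon$ on every item, she wins a set $T\supseteq\Win(b,p)$ and pays at most $v(T)/2+\varepsilon m$. Hence she can secure expected utility arbitrarily close to $g/2$ on heads.

The next two lemmas are versions of the price truncation and price sampling arguments of Feldman et al.~\cite{FFGL13}.

\begin{lemma}[Pruning]\label{lem:prune}
For every set $S$, vector $p\ge0$ and $\eta>0$, there is $S^\circ\subseteq S$ such that $v(S\setminus S^\circ)\le p(S)/\eta$ and $p(T\cap S^\circ)\le\eta\,v(T)$ for all $T$.
\end{lemma}

\begin{proof}
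Let $X$ be a maximal subset of $S$ with $p(X)\ge\eta v(X)$, and put $S^\circ=S\setminus X$. The first inequality is immediate. If a nonempty $T\subseteq S^\circ$ had $p(T)\ge\eta v(T)$, then subadditivity would give $p(X\cup T)\ge\eta v(X\cup T)$, contradicting maximality. The second inequality follows by monotonicity.
\end{proof}

We always choose $S^\circ$ by a fixed rule, so that it is a function of $(S,p,\eta)$.

\begin{lemma}\label{lem:fixed}
For every fixed set $X$, we have $v(X)\le2g+4\,\E\,p(X)$.
\end{lemma}

\begin{proof}
Let $p^1,p^2$ be independent copies of $p$. Prune $X$ against $p^k$ with $\eta=1/2$ to obtain $X^k$, and let $q^k$ agree with $p^k$ on $X^k$ and vanish elsewhere. Both $q^k$ are safe. An item of $X^1\cap X^2$ lies in $\Win(q^1,p^2)$ or in $\Win(q^2,p^1)$. Therefore
\[
v(X)\le 2p^1(X)+2p^2(X)+v(\Win(q^1,p^2))+v(\Win(q^2,p^1)).
\]
Since $q^1$ is independent of $p^2$, and $q^2$ of $p^1$, the last two terms each have expectation at most $g$.
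\end{proof}

On tails, a bidder has a good bid that depends only on her own valuation. It uses the logarithmic approximation of subadditive functions by additive ones~\cite{D07,BR11}, whose proof we recall in Appendix~\ref{app:additive}.

\begin{lemma}\label{lem:additive}
For every nonempty $S$ there is $a^S\ge0$, supported on $S$, with $a^S(T)\le v(T)$ for all $T$ and $a^S(S)\ge v(S)/H_{|S|}$.
\end{lemma}

Let $\hat\beta_i$ be the bid with vectors $a^S/2$ for the valuation $v_i$. Then $\hat\beta_i\le v_i/2$, so with this bid bidder $i$'s utility on tails is at least her declared value for the bundle she receives.

\paragraph{Accounting.} Fix a coarse equilibrium with expected welfare $W$. Let $R_1$ and $R_2$ be the expected revenues on heads and on tails. Let $g_i(v_i)$ be the quantity $g$ for bidder $i$, with the competing bids conditioned on $v_i$, and put $G=\sum_i\E\,g_i(v_i)$. Let $d_i$ be the declared value of the bundle that $i$ receives on tails if she alone switches to $\hat\beta_i$, and put $D=\sum_i\E\,d_i$.

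A bidder can change both parts of her bid at once. The total expected utility is therefore at least $(G/2+D)/2$. Welfare is utility plus revenue, so
\begin{equation}\label{eq:account}
2W\ge G/2+R_1+D+R_2 .
\end{equation}
In particular, both revenues are finite.

For each valuation profile, fix an optimal allocation $S_1^*,\dots,S_n^*$. Given an integer $t\ge1$, call a bundle \emph{small} if it has at most $t\ell$ items and \emph{large} otherwise. Write $\OPT=\OPT_{\rm small}+\OPT_{\rm large}$ accordingly. The following lemma is the argument of Babaioff, Lucier, Nisan and Paes Leme~\cite{BLNP14} for auctions that maximize declared welfare.

\begin{lemma}\label{lem:small}
$\OPT_{\rm small}\le4tH_\ell\,(D+R_2)$.
\end{lemma}

\begin{proof}
Fix the valuations and bids. Split each small $S_i^*$ into at most $t$ pieces of size at most $\ell$, and let $S_i$ be a most valuable piece. Put $S_i=\emptyset$ if $S_i^*$ is large or empty. For small $S_i^*$ we have $\hat\beta_i(S_i)\ge v_i(S_i^*)/(2tH_\ell)$.

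Let $(T_k)$ be the actual allocation on tails, with declared welfare $R$. For $j\in T_k$, let $P_j$ be the $j$th coordinate of a fixed vector $\beta_k^S$ attaining $\beta_k(T_k)$. Put $P_j=0$ on unallocated items. Then $P([m])=R$.

Suppose that $i$ switches to $\hat\beta_i$. Giving $S_i$ to her and $T_k\setminus S_i$ to each $k\ne i$ has declared welfare at least $\hat\beta_i(S_i)+R-\beta_i(T_i)-P(S_i)$. In every allocation, the other bidders contribute at most $R$. Hence
\[
d_i\ge\hat\beta_i(S_i)-\beta_i(T_i)-P(S_i).
\]
The $S_i$ are disjoint, so $\sum_i\hat\beta_i(S_i)\le\sum_id_i+2R$. Taking expectations gives $\OPT_{\rm small}\le2tH_\ell(D+2R_2)$.
\end{proof}

\begin{theorem}\label{thm:warmup}
Auction~\ref{auc:main} has price of anarchy at most $8\lceil\sqrt m\rceil$.
\end{theorem}

\begin{proof}
Take $\ell=1$ and $t=\lceil\sqrt m\rceil$, so that at most $t$ optimal bundles are large. Apply Lemma~\ref{lem:fixed} to bidder $i$ with $X=[m]$, conditioning on $v_i$ and on the event that $S_i^*$ is large. Multiply by the conditional probability of that event. Values are nonnegative, so this probability times the conditioned $g$ is at most $g_i(v_i)$. Also, $p([m])$ is at most the revenue on heads. Averaging over $v_i$ and summing over bidders gives $\OPT_{\rm large}\le2G+4tR_1$. Lemma~\ref{lem:small} and~\eqref{eq:account} now give $\OPT\le8tW$.
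\end{proof}

This proof charges each large winner for the price of the whole market. We would like to charge her only for her own optimal bundle, but under correlation she does not know that bundle. Guessing it independently does not help, because the guess may be expensive exactly when the true bundle is cheap.

\section{Bidding from Many Samples}\label{sec:samples}

The remedy is to draw many independent pairs of a target bundle and a price vector, and to bid on several of the bundles together. An item missed by every sample is rarely needed, so it is responsible for only a small part of the expected total price.

\begin{lemma}\label{lem:main}
Let $v$ be subadditive, and let $(S,p)$ be a random set and a random nonnegative vector with an arbitrary joint distribution. For every integer $r\ge1$,
\[
\E\,v(S)\le(r+2)\,g+2r\,\E\,p(S)+\frac4{r^2}\,\E\bigl[p([m])\,\one\{S\ne\emptyset\}\bigr].
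\]
\end{lemma}

\begin{proof}
As in Theorem~\ref{thm:warmup}, we may condition on $S\neq\emptyset$ and multiply by its probability at the end. So assume that $S$ is always nonempty.

Draw independent copies $(S^k,p^k)$ of $(S,p)$ for $k=0,1,\dots,r^2$. Prune $S^k$ against $p^k$ with $\eta=1/(2r)$ to obtain $A^k$. Let $q^k$ agree with $p^k$ on $A^k$ and vanish elsewhere. Split the indices $1,\dots,r^2$ into $r$ groups of size $r$, and let $b^h$ be the sum of the $q^k$ in group $h$. Each $b^h$ is safe and independent of $p^0$.

Partition $A^0$ into two sets. The set $Q$ consists of the items $j\in A^0$ such that $p_j^0>p_j^k$ for every $k\ge1$ with $j\in A^k$. The set $C$ consists of the rest. Each item of $C$ lies in some $\Win(b^h,p^0)$, so $\E\,v(C)\le rg$.

Now fix an item $j$. At most one index $k\in\{0,\dots,r^2\}$ can have $j\in A^k$ together with a strictly larger price for $j$ than every other such index. By symmetry, $\Pr[j\in Q]\le1/(r^2+1)$. Lemma~\ref{lem:fixed} is an inequality between numbers for each fixed set, so we may average it over the distribution of $Q$:
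\[
\E\,v(Q)\le2g+4\sum_j\Pr[j\in Q]\;\E\,p_j\le2g+\frac4{r^2}\,\E\,p([m]).
\]
Finally, $v(S^0)\le v(S^0\setminus A^0)+v(C)+v(Q)$, and the first term is at most $2r\,p^0(S^0)$ by Lemma~\ref{lem:prune}.
\end{proof}

\begin{lemma}\label{lem:large}
Let $S_1,\dots,S_n$ be disjoint bundles depending on the valuation profile, of which at most $r^3$ are nonempty. Then $\sum_i\E\,v_i(S_i)\le6r\,(G/2+R_1)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:main} to each bidder $i$, conditioned on $v_i$, with target $S_i$. Her vector of competing bids is coordinatewise at most the vector $P$ of winning bids, and $\E\,P([m])=R_1$. Disjointness gives $\sum_iP(S_i)\le P([m])$. Summing over bidders,
\[
\sum_i\E\,v_i(S_i)\le(r+2)G+2rR_1+\frac4{r^2}\cdot r^3R_1\le3rG+6rR_1.\qedhere
\]
\end{proof}

\subsection{Our Auctions}

\begin{theorem}\label{thm:general}
In every coarse equilibrium, the following bounds hold.
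\begin{center}
\begin{tabular}{|c|c|}
\hline
Auction & Upper bound on $\OPT/W$\\
\hline
Auction~\ref{auc:general}, any $\ell$ & $12\lceil n^{1/3}\rceil$\\
\hline
Auction~\ref{auc:main} & $12\lceil m^{1/4}\rceil$\\
\hline
Auction~\ref{auc:general}, any $\ell$ & $12\lceil(mH_\ell/\ell)^{1/4}\rceil+8H_\ell$\\
\hline
\end{tabular}
\end{center}
If values are integers in $[0,V]$ and all submitted numbers must be multiples of $1/(4m^2)$ in $[0,V]$, then the bounds hold after doubling.
\end{theorem}

\begin{proof}
For the first row, apply Lemma~\ref{lem:large} to the whole optimal allocation with $r=\lceil n^{1/3}\rceil$, and use~\eqref{eq:account}.

For the other rows, put $r=\lceil(mH_\ell/\ell)^{1/4}\rceil$ and $t=\lceil r/H_\ell\rceil$. The number of large optimal bundles is at most
\[
\frac m{t\ell}\le\frac{mH_\ell}{r\ell}\le r^3.
\]
Apply Lemma~\ref{lem:large} to the large bundles and Lemma~\ref{lem:small} to the small ones. By~\eqref{eq:account},
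\[
\OPT\le6r\,(G/2+R_1)+4tH_\ell\,(D+R_2)\le\max\{12r,\,8tH_\ell\}\,W.
\]
For $\ell=1$ we have $tH_\ell=r$, and in general $tH_\ell\le r+H_\ell$. The statement about discrete bids is proved in Appendix~\ref{app:discrete}.
\end{proof}

The first two rows prove Theorem~\ref{thm:upper}. For the upper bound in Theorem~\ref{thm:tradeoff}, we may assume that $m$ is large. Take $\ell=\lfloor\log_mB\rfloor-3$, so that $\ell\ge\frac15\log_mB$. A discrete bid consists of at most $m+\ell m^\ell$ numbers of $O(\log m)$ bits each, which is at most $m^{\ell+3}\le B$ bits. The third row is then $O\bigl((m/\log B)^{1/4}\sqrt{\log m}+\log m\bigr)$. Together with the first row, this gives the claimed bound.

\section{Lower Bounds}\label{sec:lb}

We adapt the center-and-petal construction of Dobzinski, Nisan and Oren~\cite{DNO14}. Each bidder has many clauses. All but one lie almost entirely in a small center that everyone shares. The remaining clause lies in a petal that she shares with $r-1$ other bidders. She cannot tell which clause this is, so her bid says little about it, and the auctioneer cannot divide the petal well.

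With independent random clauses, some ordinary clauses meet the petal in a growing number of items, and this would cost us a nonconstant factor. We prevent it by placing the clauses according to an error-correcting code.

\begin{lemma}\label{lem:code}
Let $r,q\ge2$, $\ell\ge1$ and $s\ge r\ell$ be integers. Let $\mathcal C\subseteq[q]^s$ be a set of at least $B$ words, any two of which agree in at most $\ell$ positions. If $n\ge qr^2$ and $m\ge2sqr^2$, then there is a distribution of binary XOS valuations on which every strategy profile of every $B$-bit auction has expected welfare at most $8\,\OPT/r$.
\end{lemma}

\begin{proof}
Surplus bidders get the zero valuation and surplus items are worthless, so assume $n=qr^2$. Divide the bidders into $qr$ groups of size $r$. Put $N=q-1+qr$. The items are the triples in $[s]\times[N]\times[r]$, and there are at most $2sqr^2$ of them. We call $\{(c,x)\}\times[r]$ a \emph{block}. Draw the valuations as follows.
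\begin{enumerate}
\item Independently for each $c\in[s]$, choose a uniformly random partition of $[N]$ into a set $C_c$ of size $q-1$ and one element $\pi_{c,h}$ for each group $h$. Let $\Sigma$ denote all these choices. The blocks $(c,x)$ with $x\in C_c$ form the \emph{center}. The blocks $(c,\pi_{c,h})$ form the \emph{petal} of group $h$.
\item Independently for each bidder $i$, say in group $h$, choose $J_i\in\mathcal C$ uniformly. For each $c$, choose a uniformly random bijection $\phi_{i,c}:[q]\to C_c\cup\{\pi_{c,h}\}$ subject to $\phi_{i,c}(J_i(c))=\pi_{c,h}$.
\item Independently for each $i$ and $f\in\mathcal C$, choose $y_{i,f}\in[r]^s$ uniformly. Bidder $i$ has the clauses
\[
K_{i,f}=\bigl\{(c,\;\phi_{i,c}(f(c)),\;y_{i,f}(c)):c\in[s]\bigr\},\qquad f\in\mathcal C.
\]
\end{enumerate}
The center has at most $sqr=ns/r$ items, and the petals have $ns$ items in total. The \emph{special} clause $K_{i,J_i}$ lies in the petal of $i$'s group. Every other clause of hers has at most $\ell$ items outside the center.

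Each petal item belongs to some special clause with probability $1-(1-1/r)^r\ge1-1/e$. Giving it to an owner of such a clause shows that
\begin{equation}\label{eq:opt}
\OPT\ge(1-1/e)\,ns.
\end{equation}

The random choices of the auction and of the strategies are independent of the instance, so we may fix them. The bid $M_i$ is then a function of $(\phi_i,y_i)$. Let $Y_i=y_{i,J_i}$, and let $Z_i$ consist of $\Sigma$, $\phi_i$, $J_i$ and the other bidders' bids. We measure information in nats. The following averaging argument for a hidden clause is the one used by Braverman, Mao and Weinberg~\cite{BMW18}.

\begin{claim}\label{claim:info}
$I(Y_i;M_i,Z_i)\le1$.
\end{claim}

\begin{proof}
Given any value of $J_i$, the maps $\phi_{i,c}$ are independent uniformly random injections from $[q]$ to $[N]$. Hence $J_i$ is independent of $\phi_i$. Also, $y_i$ is independent of $Z_i$, so $Y_i$ is uniform and independent of $Z_i$.

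For fixed $\phi$ and $f$, let $\iota(\phi,f)$ be the mutual information between $y_{i,f}$ and the bid computed from $(\phi,y_i)$. The strings $y_{i,f}$ are independent, so $\sum_f\iota(\phi,f)\le B\ln2$. Consequently
\[
I(Y_i;M_i,Z_i)=I(Y_i;M_i\mid Z_i)=\E\,\iota(\phi_i,J_i)\le\frac{B\ln2}{|\mathcal C|}\le1.\qedhere
\]
\end{proof}

Let $T_i$ be the bundle allocated to $i$, and let $A_i$ be its intersection with her group's petal. Both are determined by $(M_i,Z_i)$. Put $X_i=|T_i\cap K_{i,J_i}|$. We use the standard variational inequality
\[
\E\,F(Y,U)\le I(Y;U)+\E_U\ln\E_{Y'}e^{F(Y',U)},
\]
where $Y'$ is a copy of $Y$ independent of $U$. Take $Y=Y_i$, $U=(M_i,Z_i)$ and $F=X_i$. If $A_i$ has $a_c$ items in block $(c,\pi_{c,h})$, then the inner expectation is
\[
\prod_c\Bigl(1+(e-1)\frac{a_c}r\Bigr)\le\exp\bigl((e-1)|A_i|/r\bigr).
\]
By Claim~\ref{claim:info}, $\E\,X_i\le1+(e-1)\E|A_i|/r$.

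Every clause of bidder $i$ meets $T_i$ in at most $|T_i\cap\text{center}|+\ell+X_i$ items. The $T_i$ are disjoint and $\sum_i|A_i|\le ns$. Since $1\le\ell\le s/r$, the expected welfare is at most
\[
\frac{ns}r+n\ell+n+(e-1)\frac{ns}r\le\frac{5ns}r.
\]
Now use~\eqref{eq:opt} and $5/(1-1/e)<8$.
\end{proof}

It remains to choose the code. The first choice works for all $B$, and it completes the proof of Theorem~\ref{thm:tradeoff}.

\begin{theorem}\label{thm:lbgeneral}
For $B\ge2$, there is a distribution of binary XOS valuations on which every strategy profile of every $B$-bit auction loses a factor $\Omega\bigl(\min\{n^{1/3},(m/\log B)^{1/4}\}\bigr)$.
\end{theorem}

\begin{proof}
Put $\ell=\lceil\log_2B\rceil$ and $r=\lfloor\min\{(n/6)^{1/3},(m/(12\ell))^{1/4}\}\rfloor$. If $r<2$, there is nothing to prove. Otherwise take $q=6r$ and $s=r\ell$. The fraction of words in $[q]^s$ that agree with a given word in at least $\ell$ positions is at most
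\[
\binom s\ell q^{-\ell}\le(e/6)^\ell\le2^{-\ell}.
\]
Choosing words greedily therefore gives a code with at least $2^\ell\ge B$ words. Since $qr^2=6r^3\le n$ and $2sqr^2=12r^4\ell\le m$, Lemma~\ref{lem:code} applies.
\end{proof}

For polynomial $B$, Reed--Solomon codes remove the logarithm.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\mu=\min\{n^{1/3},m^{1/4}\}$. By taking $\gamma$ small, we may assume that $\mu$ is large in terms of $c$. If $m\ge\mu^5$, then $(m/\log(m^c))^{1/4}=\Omega_c(m^{1/5})=\Omega_c(\mu)$, and Theorem~\ref{thm:lbgeneral} suffices.

Suppose that $m<\mu^5$. Choose a prime $q\in[\mu/4,\mu/2]$, and put $s=q$, $\ell=\lceil10c\rceil$ and $r=\lfloor q/\ell\rfloor\ge2$. Let $\mathcal C$ consist of the evaluation tables of all polynomials of degree at most $\ell$ over $\mathbb F_q$. Two distinct words agree in at most $\ell$ positions. As $q^2\ge\mu$, we have $|\mathcal C|=q^{\ell+1}\ge\mu^{5c}\ge m^c$. Moreover, $qr^2\le q^3\le n$ and $2sqr^2\le2q^4\le m$. Lemma~\ref{lem:code} gives a loss of at least $r/8=\Omega_c(\mu)$.
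\end{proof}

\section{Discussion and Future Work}

For correlated subadditive valuations and polynomial-length bids, the optimal price of anarchy is $\Theta(\min\{n^{1/3},m^{1/4}\})$. Three features of this answer are worth noting.
\begin{itemize}
\item The \emph{worst} equilibrium of a fixed auction that ignores the distribution matches, up to a constant, the worst-case guarantee of the \emph{best} strategies in auctions designed for the distribution.
\item The optimal auction needs only $2m$ numbers from each bidder. Longer bids of any fixed polynomial length improve the guarantee by at most a constant factor.
\item The auctioneer's work is elementary: it compares bids item by item or computes one matching.
\end{itemize}

For superpolynomial bid lengths, Theorem~\ref{thm:tradeoff} leaves a logarithmic gap. We also do not address how bidders compute equilibria. The deviations in Lemma~\ref{lem:main} use the conditional distribution of optimal bundles, and it would be useful to know whether efficient learning rules reach the same guarantee.

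\appendix

\section{Further Related Work}\label{app:related}

Roughgarden, Syrgkanis and Tardos~\cite{RST17} survey the price of anarchy in auctions, including what is known under correlation. Smoothness arguments~\cite{ST13} extend to correlated valuations when the deviation depends only on the bidder's own valuation, as in~\cite{LB10,BLNP14}. Our deviation on tails is of this kind. Our deviation on heads depends on the equilibrium, as in~\cite{FFGL13}. Treating small optimal bundles by a matching goes back to~\cite{DNS05}, where large bundles are handled by selling all items together. Randomizing between two simple auctions was used for valuations with complements by Feldman, Friedler, Morgenstern and Reiner~\cite{FFMR16}.

Assadi~\cite{A17} proved that simultaneous protocols with polynomial communication cannot \emph{estimate} the optimal welfare within a factor $m^{1/3-\varepsilon}$. He observed that this leaves room for a better \emph{allocation}, provided the auctioneer does not learn its value. There is accordingly no conflict with Theorem~\ref{thm:upper}: our analysis bounds utility plus revenue, and the auctioneer observes only revenue.

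\section{Deferred Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:additive}}\label{app:additive}

Starting from $S$, repeatedly remove a nonempty subset $X$ of the remaining items that minimizes $v(X)/|X|$. Give each of its items the weight $v(X)/|X|$. By subadditivity, the total weight is at least $v(S)$.

Fix $T\subseteq S$ and list its items in order of removal. When the $k$th item from the end is removed, at least $k$ items of $T$ are still present, and they form a candidate for $X$. That item therefore has weight at most $v(T)/k$. So $T$ has total weight at most $H_{|S|}v(T)$. Dividing the weights by $H_{|S|}$ gives $a^S$. The inequality for general $T$ follows by monotonicity. \qed

\subsection{Discrete bids}\label{app:discrete}

Suppose that values are integers in $[0,V]$ with $V\ge1$, and put $\varepsilon=1/(4m^2)$. The definition of $g$, and Lemmas~\ref{lem:main} and~\ref{lem:large}, do not require safe vectors to be legal bids. Only the two deviations need to change.

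\emph{Heads.} Call $j$ null if $v(\{j\})=0$. By subadditivity, removing null items does not change the value of a bundle. Given a safe $b$, bid zero on null items. On every other item, bid the smallest multiple of $\varepsilon$ strictly above $b_j$, which is at most $V$. The bundle $T$ won contains every non-null item of $\Win(b,p)$. If $T$ contains only null items, the payment is zero. Otherwise $v(T)\ge1$, and the payment is at most $v(T)/2+\varepsilon m\le3v(T)/4$. In both cases the utility is at least $v(\Win(b,p))/4$. Thus~\eqref{eq:account} holds with $G/4$ in place of $G/2$.

\emph{Tails.} Round each coordinate of $a^S/2$ down to a multiple of $\varepsilon$. The declared value is still at most $v/2$. If $|S|\le\ell$ and $v(S)\ge1$, the rounding loses at most $\ell\varepsilon\le v(S)/(4H_\ell)$. So $\hat\beta(S)\ge v(S)/(4H_\ell)$ whenever $|S|\le\ell$, and Lemma~\ref{lem:small} holds with $8tH_\ell$ in place of $4tH_\ell$.

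Since $6r(G/2+R_1)\le12r(G/4+R_1)$, every bound in Theorem~\ref{thm:general} at most doubles. \qed

\end{document}
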